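\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\LL}{\mathsf L}
\newcommand{\calN}{\mathcal N}
\newcommand{\calV}{\mathcal V}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}
\title[Asymptotic stability without spectral assumptions]{Asymptotic stability without spectral assumptions for 1D Schr\"odinger solitary waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

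\begin{abstract}
We consider nonlinear Schr\"odinger equations on the line whose nonlinearity behaves at small amplitude like a defocusing power of order $1<p<3$, where $p=2$ or $p$ is not the quotient of an even by an odd integer. We prove that every ground state satisfying the slope condition for orbital stability is locally asymptotically stable under arbitrary small $H^1$ perturbations. The linearized matrix Schr\"odinger operator may have threshold resonances and any number of internal modes, and no Fermi golden rule is assumed. The damping comes from zeros of the solution in the tail of the solitary wave. The result applies to all solitary waves of the quadratic-cubic equation.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In this article, we study solutions of the nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
i\partial_t\psi+\partial_x^2\psi+f(\psi)=0,\qquad f(z)=F(|z|^2)z,\qquad \psi\colon\R_t\times\R_x\to\C,
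\end{equation}
that start near a solitary wave $e^{i\omega t}\phi_\omega(x)$. Here $\omega>0$, and the ground state $\phi_\omega$ is a positive even $H^1$ solution of $-\phi''+\omega\phi=f(\phi)$. For a class of nonlinearities that are defocusing and long range at small amplitude, we show that the usual criterion for orbital stability already implies asymptotic stability.

\subsection{Motivation}
The linearization of \eqref{nls} at a solitary wave is governed by
\begin{equation}\label{H}
\mathcal H=\begin{bmatrix}-\partial_x^2+\omega-V_1&-V_2\\ V_2&\partial_x^2-\omega+V_1\end{bmatrix},\qquad V_2=F'(\phi_\omega^2)\phi_\omega^2,\quad V_1=F(\phi_\omega^2)+V_2 .
\end{equation}
Two spectral features obstruct decay. A resonance at the thresholds $\pm\omega$ slows the local decay of $e^{it\mathcal H}$ to $|t|^{-1/2}$, see \cite{Li1}. An eigenvalue in $(0,\omega)$, called an internal mode, does not decay at all. Theorems on asymptotic stability therefore usually exclude the resonance, impose non-resonance conditions on the internal modes, and assume that certain nonlinear coupling constants do not vanish (the Fermi golden rule). These hypotheses are hard to verify, and they can fail along a branch of ground states.

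Some hypothesis is needed, since the soliton of the cubic NLS is an $H^1$ limit of breathers \cite[Section 2.3]{Ge}. It is natural to ask for a condition on $F$ alone under which every orbitally stable ground state is asymptotically stable. We give such a condition, and it concerns only the behavior of $F$ near zero.

The mechanism is the following. A perturbation that does not leave the solitary wave oscillates in its tail at frequencies below $\omega$, so it decays more slowly in space than $\phi_\omega$. Where the two have equal size, $\psi$ has zeros. The function $|\psi|^{p-1}\psi$ is not smooth at a zero, and this singularity emits waves of arbitrarily high frequency. This emission takes the place of the Fermi golden rule.

\subsection{Main result}
We work under the following hypotheses.
\begin{assumption}\label{ass}\
\begin{enumerate}
\item[(A1)] $F\in C^\infty((0,\infty))$ is real. There are $1<p<3$ and $c_0,\gamma_0>0$ such that, as $s\to0$,
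\[
F(s)=-c_0s^{\frac{p-1}2}\big(1+O(s^{\gamma_0})\big),\qquad s^jF^{(j)}(s)=O\big(s^{\frac{p-1}2}\big)\quad\text{for all }j\ge1 .
\]
\item[(A2)] Either $p=2$, or $p$ is not the quotient of an even by an odd integer.
\item[(A3)] There is a ground state $\phi_{\omega_0}$, and $\frac{d}{d\omega}\|\phi_\omega\|_{L^2}^2>0$ at $\omega=\omega_0$.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{main}
Suppose (A1)--(A3) hold. There is $\eps_0>0$ such that, if $\eps:=\|\psi(0)-\phi_{\omega_0}\|_{H^1(\R)}<\eps_0$, then the solution of \eqref{nls} is global and the following holds. There are $\beta_+\in\R$ and $C^1$ functions $\omega(t),\gamma(t),y(t)$ with $|\beta_+|+|\omega(t)-\omega_0|\lesssim\eps$ such that, for every $R>0$,
\[
\lim_{t\to\infty}\ \sup_{|x|\le R}\big|e^{-i\gamma(t)}\psi(t,y(t)+x)-e^{i\beta_+x}\phi_{\omega(t)}(x)\big|=0 .
\]
Moreover, $\dot y(t)\to2\beta_+$ and $\dot\omega(t)\to0$.
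\end{theorem}

Let us comment on this statement.
\begin{enumerate}
\item Nothing is assumed about $\mathcal H$. It may have a threshold resonance and any number of internal modes with arbitrary frequencies, and the Fermi golden rule constants may vanish. There is no exceptional set of frequencies $\omega_0$. The data need no symmetry and no decay beyond $H^1$.
\item There are no breathers near $\phi_{\omega_0}$. Indeed, if $\{\psi(t,y(t)+\cdot)\}$ is precompact in $H^1$, then $\psi$ approaches a solitary wave in $H^1$ along a sequence of times. Orbital stability backward in time shows that $\psi$ is a solitary wave.
\item Condition (A2) admits all irrational $p$, and values such as $\frac32,\frac53,2,\frac52$. It is used only to see that one explicit Fourier transform does not vanish. We do not know whether it can be removed.
\item The conclusion is local asymptotic stability in the sense of \cite{Ge}. We do not prove a decay rate, the convergence of $\omega(t)$, or a description of the radiation. The defocusing sign in (A1) is essential to the proof, so the pure power focusing equation is not covered.
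\end{enumerate}

Set $\nu:=\frac2{p-1}>1$. We call a solution of \eqref{nls} on $\R\times\R$ \emph{localized} if it is bounded in $H^1$ and $|\psi(t,x)|\le C_0\jap x^{-\nu}$. Theorem~\ref{main} will follow from a rigidity theorem.

\begin{theorem}\label{rigid}
Suppose (A1)--(A3) hold. For every $C_0$ there is $\eps_1>0$ such that every localized solution with $\sup_t\inf_{\gamma,y}\|\psi(t)-e^{i\gamma}\phi_{\omega_0}(\cdot-y)\|_{H^1}\le\eps_1$ is of the form $e^{i(\omega t+\gamma)}\phi_\omega(x-y)$.
\end{theorem}

\subsection{Previous works}
Asymptotic stability on the line was first proved by Buslaev--Perel'man \cite{BP1,BP2}; see also \cite{BS}. Collot--Germain \cite{CG} reached nonlinearities of cubic order, when there are no internal modes or threshold resonances. The nonlinear Fermi golden rule goes back to Sigal \cite{Si}. In the energy space, Martel \cite{M1,M2}, Rialland \cite{Ri} and Cuccagna--Maeda \cite{CM1} proved local asymptotic stability for particular equations and parameter ranges, in which the spectrum and the golden rule can be analyzed. We refer to the surveys \cite{CM2,Ge}.

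In the presence of a threshold resonance, the linear theory is due to Li \cite{Li1}. The cubic soliton is asymptotically stable under localized perturbations. This was shown by inverse scattering in \cite{CP}, and perturbatively in \cite{LL,Li2} using the null structure found in \cite{Li1}. For the difficulties that a resonance causes in the energy space, see \cite{PP}. We are not aware of an earlier result for a non-integrable NLS on the line that treats arbitrary $H^1$ perturbations with no information on the spectrum.

Several of our tools have precedents. The reduction to a rigidity theorem follows Martel--Merle \cite{MM}. The functional of Section~\ref{s2} is related to the interaction Morawetz estimates of \cite{CKSTT,PV} and to their exterior versions by Soffer--Stewart \cite{SS}. Treating $x$ as the evolution variable is standard in the study of breathers \cite{Co,GGSZ}. Lemma~\ref{positive} is the argument of Collot--Germain--Pacherie \cite{CGP}, applied also inside the spectral gap. The loss of regularity at zeros for non-smooth powers appears in \cite{CDW}. Section~\ref{s5} uses the Hermite structure of multiple zeros, known for parabolic equations \cite{An}, and ideas from the theory of mean motion \cite{JT}.

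\subsection{On the solitary waves of the quadratic-cubic NLS}
The equation
\begin{equation}\label{qc}
i\partial_t\psi+\partial_x^2\psi-|\psi|\psi+|\psi|^2\psi=0
\end{equation}
satisfies (A1) and (A2) with $p=2$. It has a ground state for every $\omega>0$. From $(\phi')^2=\omega\phi^2+\frac23\phi^3-\frac12\phi^4$ we compute
\[
\|\phi_\omega\|_{L^2}^2=4\sqrt\omega+\frac{4\sqrt2}3\Big(\frac\pi2+\arctan\frac{\sqrt2}{3\sqrt\omega}\Big),\qquad \frac d{d\omega}\|\phi_\omega\|_{L^2}^2=\frac{18\sqrt\omega}{9\omega+2}>0 .
\]
\begin{corollary}
Every solitary wave of \eqref{qc} is asymptotically stable in the sense of Theorem~\ref{main}.
\end{corollary}
By scaling, adding $-\eta|\psi|\psi$ to the cubic NLS makes its soliton locally asymptotically stable in $H^1$, however small $\eta>0$ is. For the general nonlinearity $-|\psi|^{p-1}\psi+|\psi|^{q-1}\psi$, the frequencies that satisfy (A3) are studied in \cite{KLT}.

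\subsection{Organization of the article}
In Sections~\ref{s2} and~\ref{s3} we show that limits of $\psi$ as $t\to\infty$ are localized solutions, and we estimate such solutions far from the origin. Section~\ref{s4} contains two facts about the linearized operator. Section~\ref{s5} bounds from below the radiation emitted by the zeros of an exponential sum. In Section~\ref{s6} we show that the tail of a localized solution is such a sum. Section~\ref{s7} completes the proofs.

\subsection{Notation}
We write $A=-i\partial_t$, so that \eqref{nls} reads $(\partial_x^2-A)\psi=-f(\psi)$, and $\|v(x)\|=\sup_t|v(t,x)|$. The \emph{spectrum} of $v$ is the support of its Fourier transform in $t$. A bounded function with finite spectrum is a trigonometric polynomial in $t$. For a multiplier $m(A)$, we denote by $\|m\|_W$ the total mass of its convolution kernel, and we use Carlson's inequality $\|m\|_W\lesssim\|m\|_{L^2}^{1/2}\|m'\|_{L^2}^{1/2}$. The cutoff $\chi$ is smooth and even, equals $1$ on $[-1,1]$, and is supported in $[-2,2]$. Note that $p\nu=\nu+2$, and that $|\nabla^jf(z)|\lesssim_j|z|^{p-j}$ for bounded $z$.

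\section{Localization of limit solutions}\label{s2}
We recall some standard consequences of (A1) and (A3). The ground state belongs to a smooth family $\phi_\omega$, with $\phi_\omega'<0$ on $(0,\infty)$ and
\[
\phi_\omega=c_\omega e^{-\sqrt\omega|x|}\big(1+O(e^{-c|x|})\big),\qquad|\partial_x^j\phi_\omega|\lesssim\phi_\omega,\qquad|\partial_\omega\phi_\omega|\lesssim\jap x\phi_\omega .
\]
It is orbitally stable \cite{GSS,We}. A solution that starts $\eps$-close to its orbit is global and decomposes uniquely as
\begin{equation}\label{mod}
\psi=S+v,\qquad S=e^{i(\beta(x-y)+\gamma)}\phi_\omega(x-y),\qquad\|v\|_{H^1}+|\beta|+|\omega-\omega_0|\lesssim\eps .
\end{equation}
Here the parameters are $C^1$ in $t$, and $v$ is symplectically orthogonal to the four-parameter family of solitary waves. The modulation equations give
\begin{equation}\label{modeq}
|\dot\omega|+|\dot\beta|+|\dot y-2\beta|+|\dot\gamma-\omega-\beta^2|\lesssim\int|v|^2e^{-c|x-y|}\ud x .
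\end{equation}
For $t_n\to\infty$, a subsequence of $\psi(t_n+t,y(t_n)+x)$ converges locally uniformly to a solution on $\R\times\R$ that stays $O(\eps)$-close to the orbit of $\phi_{\omega_0}$. We call it a \emph{limit solution}.

\begin{proposition}\label{morawetz}
There is $\beta_+=O(\eps)$ such that, after the Galilean transformation with parameter $-\beta_+$, every limit solution $\psi_\infty$ satisfies
\begin{equation}\label{morrey}
\sup_t\int_{|x|\ge R}|\psi_\infty|^2\ud x+\int_I\int_{R\le|x|\le2R}|\partial_x\psi_\infty|^2\ud x\ud t\lesssim R^{1-2\nu}
\end{equation}
for all large $R$ and all intervals with $|I|\le R^2$. The constants do not depend on $\eps$.
\end{proposition}
\begin{proof}
Let $\rho=|\psi|^2$, $j=\Im(\bar\psi\psi_x)$ and $\Pi(\rho)=\int_0^\rho F-\rho F(\rho)$. Then
\begin{equation}\label{cons}
\rho_t=-2j_x,\qquad j_t=-\partial_x\big(2|\psi_x|^2-\tfrac12\rho_{xx}+\Pi(\rho)\big),
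\end{equation}
and $\Pi(\rho)\simeq|\psi|^{p+1}$ for small $\psi$ by (A1). Let $\zeta_+\in C^3$ vanish for $z\le1$ and equal $1$ for $z\ge4$, with $\zeta_+'>0$ on $(1,4)$ and $|\zeta_+'''|\lesssim(\zeta_+')^{2/(p+1)}$. Put $\zeta_-(z)=\zeta_+(-z)$, $\zeta_0=1-\zeta_+-\zeta_-$ and $w(z)=\int_0^z\zeta_0$.

Let $r(t)\ge R_0$ be Lipschitz with $|\dot r|\le2/r$. For $R_0$ large and $\eps$ small, the equation $\int w(\frac{x-\xi}r)\rho\ud x=0$ has a unique solution $\xi(t)$, and $|\xi-y|\le r/10$. With $z=(x-\xi)/r$, define
\begin{gather*}
M_\sigma=\int\zeta_\sigma(z)\rho\ud x,\qquad P_\sigma=\int\zeta_\sigma(z)j\ud x,\qquad\alpha=P_0/M_0,\qquad e=|(\partial_x-i\alpha)\psi|^2,\\
J=(P_+-\alpha M_+)-(P_--\alpha M_-),\qquad D=\frac1r\int|\zeta_0'(z)|\big(e+|\psi|^{p+1}\big)\ud x .
\end{gather*}
Differentiating the equation for $\xi$ gives $\dot\xi=2\alpha+O(1/r)$. Since $|j-\alpha\rho|\le|\psi|\sqrt e$, it follows from \eqref{cons} that
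\[
\dot P_\pm-\alpha\dot M_\pm=\frac1r\int\zeta_\pm'\Big(2e+\Pi(\rho)+O(r^{-1})|\psi|\sqrt e\Big)\ud x-\frac1{2r^3}\int\zeta_\pm'''\rho\ud x .
\]
The function $\psi$ is small on the support of $\zeta_\pm'$. By Young's inequality, the last two terms are bounded by a small multiple of $D$ plus $Cr^{-2-2\nu}$. Conservation of mass and momentum gives $M_0\dot\alpha=-\sum_\pm(\dot P_\pm-\alpha\dot M_\pm)$, and $M_\pm\ll M_0$. Hence
\begin{equation}\label{Jdot}
\dot J\ge c\,(D+|\dot\alpha|)-Cr^{-2-2\nu}.
\end{equation}

First take $r=\sqrt t$. Since $J$ is bounded, $J$ and $\alpha$ converge as $t\to\infty$. Let $\beta_+=\lim\alpha$. A Galilean transformation leaves $J$ and $D$ unchanged and reduces us to $\beta_+=0$.

Next fix $t_0\in\R$ and $R\ge R_0$, and take $r=\min\{\sqrt t,(R^2+4|t-t_n-t_0|)^{1/2}\}$. For large $n$ this equals $\sqrt t$ at $t_n/2$ and at $2t_n$. So \eqref{Jdot} gives
\[
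\int_{t_n/2}^{2t_n}(D+|\dot\alpha|)\ud t\lesssim R^{-2\nu}+o(1).
\]
In particular $|\alpha|+|\dot\xi|\lesssim1/R$ on this interval for large $n$. Let $y_\infty(t)=\lim(y(t_n+t)-y(t_n))$. For a small $c>0$ we obtain $|y_\infty(t)-y_\infty(t_0)|\lesssim R$ when $|t-t_0|\le cR^2$, and
\[
\int_{|t-t_0|\le cR^2}\int_{2R\le|x-y_\infty(t_0)|\le3R}\big(|\partial_x\psi_\infty|^2+|\psi_\infty|^{p+1}\big)\ud x\ud t\lesssim R^{1-2\nu}.
\]
By H\"older's inequality, the integral of $|\psi_\infty|^2$ over the same set is $O(R^{3-2\nu})$. The first identity in \eqref{cons} then bounds the mass at time $t_0$ in a slightly smaller annulus by $CR^{1-2\nu}$. Summing over scales, $\int_{|x-y_\infty(t)|\ge R}|\psi_\infty|^2\lesssim R^{1-2\nu}$.

Since $\nu>1$, the center of mass of $\psi_\infty$ is finite and lies within $O(1)$ of $y_\infty(t)$. It is an affine function of $t$, while $|y_\infty(t)|\lesssim\jap t^{1/2}$. So it is constant, $y_\infty$ is bounded, and \eqref{morrey} follows.
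\end{proof}

\section{Far field estimates}\label{s3}
We call a bounded, uniformly continuous function $v\in L^\infty_tL^2_x$ \emph{non-radiating} if $\sup_t\|v(t)\|_{L^2(|x|\ge R)}\to0$ as $R\to\infty$. Let $q(\tau)=\sqrt\tau$ for $\tau\ge0$. For $\tau<0$ let $q(\tau)=\pm i\sqrt{|\tau|}$, with either sign. For $r,s\ge0$ put
\[
\Gamma(\tau;r,s)=\frac{e^{-q|r-s|}-e^{-q(r+s)}}{2q}\quad(\tau>0),\qquad\Gamma(\tau;r,s)=\mathbf 1_{s>r}\frac{\sinh q(r-s)}q\quad(\tau<0).
\]
If $m_N$ is a smooth cutoff to $|\tau|\simeq N^2$, Carlson's inequality gives
\begin{equation}\label{mult}
\|m_Ne^{-qs}\|_W\lesssim\jap{Ns}^{1/2},\qquad\|m_N\mathbf 1_{\tau>0}e^{-qs}\|_W\lesssim_k\jap{Ns}^{-k}.
\end{equation}
The corresponding kernels have $L^2$ norm $O(N)$ and decay rapidly for $|t|\gg N^{-2}\jap{Ns}$.

Let $\chi_+$ be smooth, equal to $1$ on $[-1,\infty)$ and to $0$ on $(-\infty,-2]$, and set $\mathcal P_r=(\chi_+e^{-q})(r^2A)$. Its kernel is $O(r^{-2}\jap{t/r^2}^{-3/2})$, and $\mathcal P_re^{i\tau t}=e^{i\tau t-r\sqrt\tau}$ for $\tau\ge0$.

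\begin{lemma}\label{green}
Let $v$ be non-radiating and $(\partial_x^2-A)v=-h$ with $h$ bounded. For $m\in C_c^\infty(\R\setminus\{0\})$,
\begin{align}
m(A)v(x_0+r)&=(m\mathbf 1_{\tau>0}e^{-qr})(A)v(x_0)+\int_0^\infty(m\Gamma(\cdot;r,s))(A)h(x_0+s)\ud s,\label{half}\\
m(A)v(x)&=\int_\R\Big(m\frac{e^{-q|x-y|}}{2q}\Big)(A)h(y)\ud y,\label{whole}
\end{align}
provided the space-time integrals converge absolutely. If $\int\jap y^{1/2}\|h(y)\|\ud y<\infty$, both formulas extend to smooth $m$ that vanish near $0$ and are constant near $\pm\infty$, and
\begin{equation}\label{poisson}
\|v(x_0+r)-\mathcal P_rv(x_0)\|\lesssim r^{1/2}\int_0^\infty s^{1/2}\|h(x_0+s)\|\ud s .
\end{equation}
\end{lemma}
\begin{proof}
Apply Green's identity with the kernel of $m\Gamma$ as test function. On $\tau>0$ this kernel decays rapidly in $(t,s)$. On $\tau<0$ it is the restriction to $s>r$ of a free wave with frequencies away from zero. Its mass leaves every compact set, so the boundary terms at $t=\pm\infty$ vanish. This proves \eqref{half}, and \eqref{whole} on $\tau>0$ is proved in the same way. On $\tau<0$, comparing \eqref{half} with its mirror image shows that $\int(me^{\pm qy})(A)h(y)\ud y=0$, and \eqref{whole} follows. The extension is obtained by summing \eqref{mult} over dyadic $N$.

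By \eqref{whole}, a second version of \eqref{half} holds on $\tau<0$, with boundary multiplier $e^{-qr}$ and kernel $\frac12\int_{|r-s|}^{r+s}e^{-q\sigma}\ud\sigma$. Use this version on $\chi_+(r^2\tau)$, and \eqref{half} on $1-\chi_+(r^2\tau)$. The resulting expression differs from $v(x_0+r)$ by a bounded function with spectrum in $\{0\}$, hence by a constant. The constant is zero. Indeed, time means along a suitable sequence satisfy $\bar v''=-\bar h$ with $\bar v$ bounded, so that $\bar v(x_0+r)=\bar v(x_0)+\int\min(r,s)\bar h(x_0+s)\ud s$.

To bound the kernel, scale to $r=1$. Sum \eqref{mult}, and use $\|m_N(e^{-q\sigma}-1)\|_W\lesssim N\sigma$ when $N\sigma\le1$. This gives $\|\chi_+e^{-q\sigma}\|_W\lesssim\sigma^{1/2}+\sigma^{-1/2}$ and $\|(1-\chi_+)\Gamma\|_W\lesssim s^{1/2}$. So the whole kernel has norm $O(s^{1/2})$.
\end{proof}

\begin{proposition}\label{pointwise}
The limit solutions of Proposition~\ref{morawetz} are localized, with $C_0$ independent of $\eps$.
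\end{proposition}
\begin{proof}
Write $\psi$ for $\psi_\infty$. By \eqref{morrey} it is non-radiating. Let $|I|\le R^2$. The trace inequality gives $\int_I|\psi(t,x)|^2\ud t\lesssim R^{2-2\nu}$ for $x\simeq R$. On an annulus,
\[
\|\psi\|_{L^{2p}}^{2p}\lesssim\|\psi\|_{L^2}^{p+1}\big(\|\psi_x\|_{L^2}+R^{-1}\|\psi\|_{L^2}\big)^{p-1}.
\]
Since $p<3$, H\"older's inequality in time yields
\[
\|f(\psi)\|_{L^2(I\times[R,2R])}\lesssim R^{-\nu-\frac12}\big(|I|/R^2\big)^{\frac{3-p}4}.
\]
The trace bound gives $\|\chi(R^2A)\psi(2R)\|\lesssim R^{-\nu}$. For dyadic $N\ge1/R$, apply \eqref{half} with $x_0=r=R$. The boundary term is $O(R^{-\nu}(NR)^{-1})$. For $x_0+s\simeq R'\ge R$, the kernel of $m_N\Gamma$ has $L^2_t$ norm $O(1)$ and is concentrated on $|t|\lesssim R'/N$. So the integral is bounded by
\[
C\sum_{R'\ge R}R'^{-\nu}(NR')^{-\frac{3-p}4}.
\]
Summing over $N$ proves the claim for $x>0$. The case $x<0$ is symmetric.
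\end{proof}

The next lemma is a maximum principle. It is the second place where the defocusing sign is used.
\begin{lemma}\label{maxprin}
There are $R_1$ and $C$, depending on $C_0$, such that every localized solution satisfies $\sup_{x\ge x_0}\|\psi(x)\|\le C\|\psi(x_0)\|$ for all $x_0\ge R_1$.
\end{lemma}
\begin{proof}
Choose $R_1$ so that $\Pi(|\psi|^2)\ge0$ for $x\ge R_1$. If the lemma fails, there is a sequence of solutions and points with $\|\psi(x_0)\|/b\to0$, where $b=\sup_{x\ge x_0}\|\psi(x)\|$. Put $\ell=b^{-1/\nu}$ and $\tilde\psi(t,x)=b^{-1}\psi(\ell^2t,x_0+\ell x)$. On $x>0$, this function solves a linear Schr\"odinger equation with a real potential of size $O(\jap x^{-2})$, and $|\tilde\psi|\lesssim\jap x^{-\nu}$. By \eqref{poisson}, $\|\tilde\psi(x)\|\lesssim o(1)+x^{1/2}$. After a time translation, $|\tilde\psi(0,x)|\ge\frac12$ at some point of a fixed compact subset of $(0,\infty)$.

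By \eqref{half}, $(1-\chi(A/\lambda))\tilde\psi=O(\lambda^{-1/4})$ locally uniformly in $x>0$. The sequence is therefore locally equicontinuous. A subsequence converges to some $\psi_*\ne0$ with $|\psi_*|\lesssim\min(x^{1/2},x^{-\nu})$. The odd extension of $\psi_*$ belongs to $L^\infty_tL^2_x$ and solves a linear Schr\"odinger equation with a bounded real potential. So its mass is a positive constant.

Let $\varphi$ vanish near $0$, with $0\le\varphi''\in C_c^\infty(0,\infty)$. By \eqref{cons} and $\Pi\ge0$,
\[
\frac{d^2}{dt^2}\int\varphi|\tilde\psi|^2\ud x\ge-\int\varphi''''|\tilde\psi|^2\ud x .
\]
Since $\nu>1$, these integrals are uniformly bounded and the inequality passes to $\psi_*$. Averaging over long times shows that any time mean of $|\psi_*|^2$ is convex on $(0,\infty)$. It tends to zero at both ends, so it vanishes. This contradicts the conservation of mass.
\end{proof}

We also need to know that the far field produces almost no high frequencies.
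\begin{lemma}\label{slow}
Let $\psi$ be localized, $x_0>0$, and $\sup_{x\ge x_0}\|\psi(x)\|\le b\le1$. Put $\ell=b^{-1/\nu}$. For $0<\theta\le1$ and $r_0\ge0$,
\[
\int_{r_0}^\infty\jap r^{1/2}\big\|(1-\chi(A/\theta))f(\psi)(x_0+r)\big\|\ud r\lesssim\theta^{-1}b^p\big(\jap{r_0}^{-1/2}+\ell^{-1/4}\big).
\]
\end{lemma}
\begin{proof}
Let $V(r)=\min(\ell^{-2},r^{-2})$ and $D_s\psi=\psi(\cdot+s,\cdot)-\psi$. Then $|D_sf(\psi)|\lesssim V|D_s\psi|$ at $x_0+r$. Write $\psi=\chi(\ell^2A)\psi+\sum_{1/\ell\le N\le1}\psi_N$ dyadically, where the last piece contains all higher frequencies. Consider the bound
\begin{equation}\label{ind}
\|\psi_N(x_0+r)\|\lesssim b\jap{Nr}^{-3}+b(N\ell)^{-\gamma}.
\end{equation}
It is trivial for $\gamma=0$. If it holds for some $0\le\gamma<2$, then
\begin{equation}\label{diff}
\|D_s\psi(x_0+r)\|\lesssim b\min(1,\jap s/r^2)+b(\jap s/\ell^2)^{\gamma/2}.
\end{equation}
The kernels of the dyadic projections have mean zero. So the part of $f(\psi)$ at time frequency $N^2$ is bounded by $CbV(r)(\jap{Nr}^{-2}+(N\ell)^{-\gamma})$. Insert this in \eqref{half}, whose kernel has norm $O(N^{-1}\jap{Ns}^{1/2})$. The integral is $O(b(N\ell)^{-2}+b(N\ell)^{-\gamma-1/2})$. Thus \eqref{ind} holds with $\min(\gamma+\frac12,2)$ in place of $\gamma$.

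After four steps we may take $\gamma=\frac74$ in \eqref{diff}. The norm in the lemma is then at most $C\theta^{-1}bV(r)(\jap r^{-2}+\ell^{-7/4})$. We integrate and use $b\ell^{-2}=b^p$.
\end{proof}

\section{The linearized operator}\label{s4}
Fix $\omega$ near $\omega_0$, let $\phi$ be a translate of $\phi_\omega$, and write $\psi=e^{i\omega t}(\phi+u)$. With $V_1,V_2$ as in \eqref{H},
\begin{equation}\label{ueq}
(\partial_x^2-\omega-A)u+V_1u+V_2\bar u=-Q,\qquad Q=f(\phi+u)-f(\phi)-V_1u-V_2\bar u .
\end{equation}
The potentials and their derivatives are $O(\phi^{p-1})$. Our first lemma says that every internal mode has a slowly decaying tail.

\begin{lemma}\label{positive}
Let $\lambda>0$ and $\gamma>\Re\sqrt{\omega-\lambda}$. If $e_1,e_2=O(e^{-\gamma|x|})$ solve
\[
(-\partial_x^2+\omega-\lambda-V_1)e_1=V_2e_2,\qquad(-\partial_x^2+\omega+\lambda-V_1)e_2=V_2e_1,
\]
then $e_1=e_2=0$.
\end{lemma}
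\begin{proof}
We may assume that $\phi=\phi_\omega$ and that $(e_1,e_2)$ is real, and even or odd. Put $\sigma=(p-1)\sqrt\omega$ and $\mu=\sqrt{\omega+\lambda}$. As $x\to\infty$, variation of constants gives $e_1=O(e^{-(\gamma+\sigma)x})$ and $e_2=ce^{-\mu x}+O(e^{-(\gamma+\sigma/2)x})$. Iterating this, one of two things happens. Either both functions decay faster than every exponential, and then they vanish by Gronwall's inequality. Or $e_2\sim ce^{-\mu x}$ with $c\ne0$, and $e_1=o(e_2)$.

In the second case we may take $c>0$, so that $w_\pm=e_2\pm e_1$ are positive for large $x$. The operators $-\partial_x^2+\omega-V_1\pm V_2$ annihilate $\phi$ and $\phi'$ respectively. Therefore, on $(0,\infty)$,
\[
\big(\phi^2(w_-/\phi)'\big)'=\lambda\phi w_+,\qquad\big(\phi'^2(w_+/|\phi'|)'\big)'=\lambda|\phi'|w_- .
\]
Integrate twice from $+\infty$. As long as $w_\pm>0$ on $(x_0,\infty)$, both quotients are positive and strictly decreasing on $[x_0,\infty)$. So positivity persists on $(0,\infty)$, and $w_-(0)>0>w_-'(0)$. This is impossible for an even or odd function.
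\end{proof}

Let $\mathbf G(\lambda)$ be convolution with the diagonal matrix with entries $e^{-q_\pm|x|}/2q_\pm$. Here $q_\pm=\sqrt{\omega\pm\lambda}$ are boundary values from $\Im\lambda>0$ with $\Re q_\pm\ge0$. Put $U=(u,\bar u)^\top$, $\mathbf Q=(Q,\bar Q)^\top$ and $\calV=\left[\begin{smallmatrix}V_1&V_2\\V_2&V_1\end{smallmatrix}\right]$. If $\psi$ is localized, \eqref{whole} gives
\begin{equation}\label{LS}
m(A)U=(m\mathbf G)(A)(\calV U+\mathbf Q),\qquad m\in C_c^\infty(\R\setminus\{\pm\omega\}).
\end{equation}
In place of the precise threshold expansions of \cite{JN,Li1}, we need only a polynomial bound, but it must be uniform in $\omega$.

\begin{lemma}\label{resolvent}
There are a constant $C$ and, for each $\omega$ near $\omega_0$, a symmetric set $\Lambda\ni0,\pm\omega$ of bounded cardinality and diameter, with the following property. Let $0<\theta\le1$. Let $n(\lambda)$ vanish within distance $\theta$ of $\Lambda$, equal $1$ outside a fixed bounded set, and satisfy $|n^{(j)}|\lesssim\theta^{-j}$. If $U$ is bounded, $\int\jap y^{1/2}\|\mathbf Q(y)\|\ud y<\infty$, and \eqref{LS} holds, then
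\[
n(A)U(x)=\int(n\mathbf R(\cdot;x,y))(A)\mathbf Q(y)\ud y .
\]
With $\varrho=\jap x+\jap y$, the kernel of $n\mathbf R(\cdot;x,y)$ has mass $O_j(\theta^{-C}\varrho^{1/2}(1+\theta T/\varrho)^{-j})$ on $|t|\ge T$, for all $j$ and $T\ge0$.
\end{lemma}
\begin{proof}
For small $\sigma>0$, the operator $\mathbf K(\lambda)=e^{-\sigma|x|}\mathbf G(\lambda)\calV e^{\sigma|x|}$ is compact on bounded continuous functions. It is holomorphic near the real axis away from $\pm\omega$. Near $\pm\omega$ it is meromorphic in $q_\mp$, with a simple pole of rank one. For large real $\lambda$, $\partial_\lambda^j\mathbf K=O(|\lambda|^{-(j+1)/2})$.

By the analytic Fredholm theorem, $(I-\mathbf K)^{-1}$ is locally a holomorphic operator function divided by a scalar holomorphic function that is not identically zero. Both depend continuously on $\omega$. By Rouch\'e's theorem, the denominator has boundedly many zeros and is bounded below by the product of the distances to them. Let $\Lambda$ consist of $0$, $\pm\omega$, and plus or minus the real parts of the corresponding values of $\lambda$.

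Put $\mathbf R=\mathbf G+\mathbf G\calV(I-\mathbf G\calV)^{-1}\mathbf G$. On the support of $n$, Cauchy's estimates give $|\partial_\lambda^j\mathbf R(\lambda;x,y)|\lesssim\theta^{-C-j}\varrho^j\jap\lambda^{-(j+1)/2}$. We solve \eqref{LS} on dyadic blocks, apply Carlson's inequality to each block and its derivatives, and sum.
\end{proof}

\section{Radiation from the zeros of an exponential sum}\label{s5}
Let $\calN(z)=|z|^{p-1}z$. We use the polynomial solutions of the free equation
\begin{equation}\label{hermite}
H_m(t,x)=e^{it\partial_x^2}x^m=x^{m\bmod2}\prod_{1\le j\le m/2}(x^2+ih_jt).
\end{equation}
The numbers $h_j$ are positive and distinct, being four times the squares of the positive Hermite roots. If a holomorphic free solution satisfies $\Psi(0,x)=cx^m+O(x^{m+1})$, then $\rho^{-m}\Psi(\rho^2t,\rho x)\to cH_m$ as $\rho\to0$.

\begin{lemma}\label{zero}
Let $\Psi=\sum_{j=0}^nd_je^{i\kappa_j^2t-\kappa_jx}$ with $n\ge1$, $d_j\ne0$ and $\kappa_0>\dots>\kappa_n\ge0$. Then $\Psi$ has a zero $(t_*,x_*)\in\R^2$ at which $\Psi_x\ne0$, and such that the nearby root $x=z(t)$ has an imaginary part that changes sign at $t_*$.
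\end{lemma}
\begin{proof}
We first show that the real zeros are isolated. Otherwise $\Psi$ and $\Psi^*(t,x)=\overline{\Psi(\bar t,\bar x)}$ vanish on a common irreducible analytic curve in $\C^2$. At a zero of $\Psi$, two terms have comparable moduli, so $(\kappa_j+\kappa_l)\Im t+\Re x=O(1)$ for some $j\ne l$. For $\Psi^*$ the sign of $\Re x$ is reversed. Hence $\Im t$ and $\Re x$ are bounded on the curve, and $e^{x^2-t^2}$ tends to zero at infinity along it. The curve is not compact, so this contradicts the maximum principle.

Put $P=e^{-i\kappa_n^2t}\Psi$, which has a nonzero limit as $\Im t\to\infty$. A nonzero real exponential sum with $n+1$ terms has at most $n$ real zeros. So $\arg P$ varies by $O(1)$ along any zero-free segment on which only $\Im t$, or only $\Re x$, varies. Suppose $x$ is real and $P(\cdot,x)$ has no real zero. Then the increment of $\arg P(\cdot,x)$ on $[-T,T]$ equals $2\pi$ times the number of zeros in $\{|\Re t|<T,\ \Im t>0\}$, up to $O(1)$.

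It follows that there are zeros with $\Im t>0$ when $x\ll-1$. There are none when $x\gg1$. Let $x^*$ be the supremum of those real $x$ for which such zeros exist. By Hurwitz's theorem, no limit of real time translates of $\Psi$ has such a zero with $x>x^*$. But $H_m(\cdot,1)$ has a zero with $\Im t>0$ when $m\ge2$. So all zeros of these limits on $\R\times\{x^*\}$ are simple in $x$. By compactness, there is $\eta>0$ such that $\Psi_x\neq0$ at all real zeros of $\Psi$ with $|x-x^*|<\eta$.

Choose $x^*-\eta<x_1<x^*<x_2<x^*+\eta$, so that the lines $x=x_1$ and $x=x_2$ contain no real zeros and $P(\cdot,x_1)$ has a zero with $\Im t>0$. By almost periodicity and Rouch\'e's theorem, it has at least $cT$ such zeros with $|\Re t|<T$. For large $T$, the winding number of $P$ around $[-T,T]\times[x_1,x_2]$ is therefore nonzero. An isolated zero of $x-z(t)$ has index zero unless $\Im z$ changes sign.
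\end{proof}

We need a quantitative statement for sequences, whose index we suppress. Let $\LL\to\infty$. A quantity is \emph{negligible} if it is $O(\LL^{-M})$ for every $M$. By passing to a subsequence, we can arrange that each of countably many given quantities is either negligible or at least $\LL^{-C}$ in modulus, for some $C$ depending on the quantity. We do so without further mention.

We call $\Psi=\sum_{j=0}^Jd_je^{i\kappa_j^2t-\kappa_jx}$ \emph{admissible} if the following holds:
\begin{itemize}
\item $J$ is fixed, and the $d_j$ and $\kappa_j$ converge;
\item the $\kappa_j$ are distinct, and each is $0$ or at least $\LL^{-C}$;
\item $\lim d_0\ne0$, and $\lim\kappa_0>\lim\kappa_j$ for $j\ge1$.
\end{itemize}
We call it \emph{nontrivial} if also $\lim\sum_{j\ge1}d_j\ne0$.

Fix $g\in C_c^\infty(-1,1)$ with $\int g=1$. Put $K=\LL^N$ and $B=K^{1/4}$. For a polynomial $\mu$ in $1/k$ with bounded coefficients, define the beam
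\[
w_\mu(t,x)=\int g(s)\mu(k)e^{ik^2t-ikx}\ud s,\qquad k=K+Bs .
\]

\begin{proposition}\label{emission}
Let $\Psi_\pm$ be admissible, with $\Psi_+$ nontrivial. Let $X\le\LL$ satisfy $\log\LL=o(X)$. Along a subsequence, there are bounded real $t_0,x_0$ and constants $N,C_1$ such that, for every large $M$ and every $\mu$,
\[
\Big|\int_{-M\log\LL}^{\LL^M}\int_\R w_1(t-t_0,x-x_0)\,\calN(\Psi_+)\ud t\ud x\Big|\ge\LL^{-C_1}
\]
far enough along the sequence, while
\[
\int_{-M\log\LL}^{\LL^M}\int_\R w_\mu(t-t_0,-x-2X-x_0)\,\calN(\Psi_-)\ud t\ud x\quad\text{is negligible.}
\]
\end{proposition}
\begin{proof}
The exponents $C$ below do not depend on $N$ or $M$, and we choose $N$ large compared with all of them.

\emph{Step 1: choice of the zero.} Apply Lemma~\ref{zero} to $\lim\Psi_+$. Near $(t_*,x_*)$ we have $\Psi_+=E(t,x)(x-z(t))$, with $E^{\pm1}$ and $z$ holomorphic and uniformly bounded. For real $t$ write $z=\alpha+ib$. The holomorphic extension of $b$ has an odd number of zeros tending to $t_*$. Group them into clusters of negligible diameter. By conjugation symmetry, some cluster has odd size $r$ and lies at negligible distance from a real point $t_0$. Put $x_0=\alpha(t_0)$, and translate time so that $t_0=0$. Up to a negligible error,
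\begin{equation}\label{bform}
b(t)=t^rb_0(t),\qquad|b_0(0)|\ge\LL^{-C},\qquad|b_0^{(j)}(t)|\lesssim\LL^{Cj}|b_0(0)|\quad\text{for }|t|\le\LL^{-C}.
\end{equation}
Since $\calN$ is locally Lipschitz, negligible changes of $\Psi_\pm$ do not matter.

\emph{Step 2: localization.} For $x\ge\LL^C$, each $\Psi_\pm$ is constant up to a negligible error, and $\int w_\mu\ud t=0$. So a smooth cutoff restricts us to $x\lesssim\LL^C$. For $|x|\le K^{1/8}$ we have $w_\mu=e^{i(K^2t-Kx)}\mathcal A$, with
\[
|\partial_t^j\partial_x^l\mathcal A|\lesssim_k(KB)^jB^l\jap{B(2Kt-x)}^{-k}.
\]
Thus only $|t|\lesssim K^{-7/8}$ matters. The region $|t|\le2K^{-9/8}$ contributes negligibly to the second integral, because $x+2X+x_0\ge1$. In the first integral, it contributes only near $x=x_0$.

\emph{Step 3: the times $K^{-9/8}\le|t|\lesssim K^{-7/8}$ contribute negligibly.} Let $\Psi$ be either sum, and put $\mathcal J(x)=\sum_{l\le J}|\partial_x^l\Psi(0,x)|$. Since $\prod_j(\partial_x+\kappa_j)\Psi=0$, the functions $\Psi(\cdot,x+\cdot)/\mathcal J(x)$ lie in a compact family of nonzero entire functions. By the argument principle, as in Lemma~\ref{zero}, the set $Z$ of zeros of $\Psi(0,\cdot)$ in $|\Im x|\le2$ has bounded cardinality. Compactness then gives
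\[
|\Psi(0,x)|\gtrsim\mathcal J(x)\min(1,\operatorname{dist}(x,Z))^J .
\]
Let $\rho=\LL^{-C}$ with $C$ large, and take a partition of unity in $x$ at scale $\rho$. At distance at least $\rho/2$ from $\Re Z$, the $j$-th time derivative of $\calN(\Psi)$ is $O(\LL^{Cj}\mathcal J^p)$. Integration by parts in $t$ shows that this region contributes negligibly.

Now let $x'\in\Re Z$. Let $m\le J$ be the order of the first Taylor coefficient of $\Psi(0,\cdot)/\mathcal J(x')$ at $x'$ that is not negligible. If $m=0$, the previous argument applies. Otherwise we subtract a negligible combination of $H_0,\dots,H_{m-1}$. Then $\Psi(\rho^2t,x'+\rho x)$ is a multiple of $H_m+o(1)$, where the remainder vanishes to parabolic order $m+1$.

In these rescaled variables, Weierstrass preparation writes $\Psi$ as a unit times $\prod_{i=1}^m(x-z_i)$. The roots of $H_m(1,\cdot)$ are simple, so the $z_i$ are holomorphic in $\sqrt t$. By \eqref{hermite}, they satisfy $|\Im z_i|\gtrsim|t|^{1/2}$ for real $t$, with one exception when $m$ is odd. The exceptional root is holomorphic in $t$, and we write it as $\tilde\alpha+i\tilde b$. Examine the Taylor coefficients of $\tilde b$. Up to a negligible error on $|t|\le\LL^{-C}$, either $\tilde b=0$, or $\tilde b$ has the form \eqref{bform} with some exponent. If $m$ is even, put $\tilde\alpha=0$.

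Substitute $x=\tilde\alpha(t)+y$. Every factor $\varpi=x-z_i$ then satisfies $|\partial_t^j\varpi|\lesssim|t|^{-j}|\varpi|$. Since $\calN$ is multiplicative, we obtain in the original variables
\[
|\partial_t^j\calN(\Psi)|\lesssim\LL^{Cj}|t|^{-j}\mathcal J(x')^p
\]
at fixed $y$. The phase $K^2t\mp Kx$ now has time derivative $K^2(1+o(1))$, and $|t|^{-1}\le KB$. Each integration by parts gains $\LL^CK^{-3/4}$. This completes Step 3 and proves the second assertion.

\emph{Step 4: the main term.} Put $y=x-\alpha(t)$ and $n_b(y)=\calN(y-ib)$. Up to a negligible error and a constant phase, the first integral equals
\[
\iint e^{iK^2t}\,\Phi(t,y)\,n_{b(t)}(y)\ud y\ud t .
\]
Here $\Phi$ is supported in $|t|\le2K^{-9/8}$, $|y|<1$, and satisfies $|\partial_t^j\partial_y^l\Phi|\lesssim(KB)^jK^l$ and $|\Phi(0,0)|\simeq1$.

Let $\varsigma(b)=|b|^{p+1}\sgn b$ if $p\ne2$, and $\varsigma(b)=b^3\log|b|$ if $p=2$. For $\varphi\in C_c^\infty(-1,1)$, small $b$ and large $k$, we claim that
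\begin{equation}\label{expand}
\int\varphi\,n_b\ud y=\sum_{j<k}b^jT_j(\varphi)+\varsigma(b)\sum_{l<k}\gamma_lb^l\varphi^{(l)}(0)+O\big(|b|^k\|\varphi\|_{C^k}\big),
\end{equation}
where the $T_j$ are distributions of order at most $k$, and $\gamma_0\neq0$. To see this, subtract from $\varphi$ its Taylor polynomial of degree $k-1$. The remainder contributes a $C^k$ function of $b$, because $|\partial_b^jn_b|\lesssim|y-ib|^{p-j}$. In $\int_{-1}^1y^ln_b\ud y$, substitute $y=|b|s$ and expand the integrand at $s=\infty$. This gives a convergent power series in $b$ plus a multiple of $b^l\varsigma(b)$. One finds $\gamma_0=-i\sqrt\pi\,\Gamma(-\frac p2)/\Gamma(\frac{1-p}2)$ for $p\ne2$, and $\gamma_0=i$ for $p=2$.

Apply \eqref{expand} to $\Phi(t,\cdot)$. Since $K|b|\lesssim K^{-1/8}$, the remainder is $O(K^{-k/8})$. The first sum is smooth in $t$ at scale $(KB)^{-1}$, so it contributes negligibly. By \eqref{bform}, up to another smooth term when $p=2$, the second sum equals $|b_0(0)|^{p+1}\varsigma(t^r)\Theta(t)$, where $|\Theta(0)|\simeq1$ and $|\Theta^{(j)}|\lesssim(KB)^j$. The standard asymptotics for a Fourier integral with one singular point give
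\[
\int e^{iK^2t}\varsigma(t^r)\Theta(t)\ud t=K^{-2r(p+1)-2}\big(c_r\Theta(0)+O(B/K)\big).
\]
Here $c_r$ is the value at $1$ of the Fourier transform of $\varsigma(t^r)$. For $p=2$ we have $\varsigma(t^r)=rt^{3r}\log|t|$, so $c_r\ne0$. For $p\neq2$, recall that $r$ is odd, so
\[
c_r=2i\,\Gamma\big(r(p+1)+1\big)\cos\frac{\pi r(p+1)}2 .
\]
This vanishes only if $rp$ is an even integer, which (A2) excludes. Taking $k$ large proves the lower bound.
\end{proof}

\section{The tail of a localized solution}\label{s6}
Suppose that Theorem~\ref{rigid} is false. Then there is a sequence of localized solutions with a common constant $C_0$, none of them a solitary wave, whose distance to the orbit of $\phi_{\omega_0}$ tends to zero uniformly in $t$. We suppress the index and pass to subsequences freely.

The center of mass is bounded, so the momentum vanishes, and we translate the center of mass to the origin. In \eqref{mod} we then have $y\to0$ and $\omega\to\omega_0$ uniformly in $t$. Put $\kappa=\sqrt{\omega_0}$ and $\delta=\sup_{t,x}|v|$. Then $\delta>0$ by \eqref{modeq}, and $\delta\to0$. From $|v|\lesssim\min(\delta,\jap x^{-\nu})$ we get $\|v\|_{L^2}\lesssim\delta^{1/2}$. The vanishing of the momentum gives $|\beta|\lesssim\delta^{1/2}$. The function $v$ is non-radiating and solves $(\partial_x^2-A)v=-h$, with
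\begin{equation}\label{hbound}
h=f(S+v)-f(S)+O(\delta^2\jap x|S|).
\end{equation}
Define the position at which the perturbation catches up with the solitary wave:
\[
X=\sup\big\{x\ge0:\ |v(t,x')|\le\tfrac12|S(t,x')|\text{ for all }t\text{ and all }|x'|\le x\big\}.
\]
Clearly $X\gtrsim\log(1/\delta)$.

\begin{lemma}\label{three}
Fix $0<\kappa_0<\kappa_1<\kappa$. Let $1\ll y_0\le\min(X,1/\delta)$, and put $b=\max_\pm\|S(\pm y_0)\|$. Then $\|\psi(x)\|\lesssim b$ for $|x|\ge y_0-1$. For $|x|\le y_0$,
\[
\|v(x)\|\lesssim be^{\kappa_1(y_0-|x|)}+\int_{|y|\le y_0}\Big(e^{-\kappa_0|x-y|}+\mathbf 1_{|y|\ge|x|}e^{\kappa_1(|y|-|x|)}\Big)\|h(y)\|\ud y .
\]
\end{lemma}
\begin{proof}
The first claim follows from Lemma~\ref{maxprin}. It implies $\int_{|y|\ge y_0}\jap{|y|-y_0}^{1/2}\|h(y)\|\ud y\lesssim b$. Let $x\ge0$, and split the time frequencies into three overlapping ranges. On $\tau\le-1$ use \eqref{half} with $x_0=x$ and $r=0$. On a range $\tau\ge\tau_0>\kappa_0^2$ use \eqref{whole}. The remaining range is a compact subset of $(-\infty,\kappa_1^2)$. There we solve the equation in $x$ backward from $y_0$. The multipliers $\cosh(s\sqrt\tau)$ and $\sinh(s\sqrt\tau)/\sqrt\tau$, cut off to this range, have norm $O(e^{\kappa_1s})$. The data at $y_0$ are $O(b)$, by the equation on $[y_0-1,y_0]$.
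\end{proof}

\begin{lemma}\label{Xlog}
We have $X\lesssim\log(1/\delta)$.
\end{lemma}
\begin{proof}
Otherwise choose $y_0\le\min(X,1/\delta)$ with $y_0/\log(1/\delta)\to\infty$. Then $be^{\kappa_1y_0}=o(\delta)$. Take $\kappa_0$ close to $\kappa$, and let $m=\sup_{|x|\le y_0}e^{\kappa_0|x|}\|v(x)\|$. Lemma~\ref{three} and \eqref{hbound} give
\[
m\lesssim o(\delta)+C_R\sup_{|x|\le R}\|v(x)\|+e^{-cR}m .
\]
For a large fixed $R$ we absorb the last term. Since $|v|=o(\delta)$ for $|x|\ge y_0$, we obtain $m\lesssim\delta\lesssim\sup_{|x|\le R}\|v(x)\|$. After a time translation and a phase rotation, $\gamma(0)=0$ and $|v(0,x)|\gtrsim\delta$ for some $|x|\le R$.

By \eqref{whole}, the high time frequencies of $v/\delta$ are uniformly small on compact sets in $x$. So $v/\delta$ converges locally uniformly to some $e^{i\omega_0t}u\ne0$. The limit satisfies \eqref{LS} with $\mathbf Q=0$, and $\|u(x)\|\lesssim e^{-\kappa_0|x|}$ for every $\kappa_0<\kappa$. By Lemma~\ref{resolvent}, $u$ has finite spectrum, so it is a trigonometric polynomial in $t$.

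For $\lambda>0$, the terms $e_1e^{-i\lambda t}+\bar e_2e^{i\lambda t}$ of $u$ vanish by Lemma~\ref{positive}. The constant term is a real combination of $i\phi_{\omega_0}$ and $\phi_{\omega_0}'$. It vanishes by symplectic orthogonality and (A3). Hence $u=0$, a contradiction.
\end{proof}

We now fix the parameter of Section~\ref{s5}:
\[
\LL=X+\exp\Big(2X\sup_t\big|\sqrt{\omega(t)}-\kappa\big|\Big).
\]
Then $\log\LL=o(X)$, so every positive power of $\delta$ is negligible. After a reflection, a time translation and a phase rotation, we have $|v(0,X)|\ge\frac14|S(0,X)|$ and $\gamma(0)=0$. From now on,
\[
\omega=\omega(0),\qquad\phi=\phi_\omega(\cdot-y(0)),\qquad a=\phi(X),\qquad u=e^{-i\omega t}\psi-\phi .
\]
Lemmas~\ref{three} and~\ref{Xlog} give
\begin{equation}\label{far}
\delta^C\lesssim a\lesssim\delta,\qquad\sup_{|x|\ge X}\|\psi(x)\|\lesssim\LL^2a .
\end{equation}
In particular, when Lemma~\ref{slow} is applied at $\pm X$, the quantity $\ell^{-1}$ is negligible.

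For $|y|\le X$ we have $|v|\le\min(\delta,|S|)$. Hence $\|h(y)\|\lesssim\delta^{1/\nu}e^{-\kappa'|y|}$ for every $\kappa'<\kappa$. Apply Lemma~\ref{three} with $y_0=X$ and with $\kappa_0$ so close to $\kappa$ that $e^{(\kappa-\kappa_0)X}\le\delta^{-1/(2\nu)}$. We find
\[
\|v(x)\|\lesssim\LL^C\phi(x)e^{-c(X-|x|)}\quad\text{for }|x|\le X .
\]

We say that an estimate holds \emph{on the window} if it holds for $|t|\le c\delta^{-1/4}$, where $c$ may be reduced finitely many times. By \eqref{modeq}, $|S-e^{i\omega t}\phi|\lesssim\delta^{1/4}\jap x\phi$ on the window for $|x|\le2X$. So on the window
\begin{equation}\label{growth}
|u|\lesssim\delta^{1/4}\quad(|x|\le2X),\qquad|u|\le\tfrac34\phi,\quad|u|\lesssim\LL^C\phi\,e^{-c(X-|x|)}\quad(|x|\le X).
\end{equation}
The multipliers that we apply below on $|x|\le2X$ have kernels of mass $O(\delta^\infty)$ outside $|t|\le\delta^{-1/8}$. By \eqref{far}, the times outside the window then contribute less than any power of $a$.

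Let $T(u)=\sum_{2\le j+l\le n_0}q_{jl}(x)u^j\bar u^l$ be the Taylor polynomial of $Q$, so that $|q_{jl}|\lesssim\phi^{p-j-l}$. By \eqref{growth}, we can fix $n_0$ so large that, on the window,
\begin{equation}\label{taylor}
Q=T(u)+O\big(\LL^Ca^pe^{-(X-|x|)}\big),\qquad|x|\le X .
\end{equation}
On the set $|u|\lesssim\min(\phi,\delta^{1/4})$, the Lipschitz constant of $T$ is $O(\delta^{c_1})$, where $c_1=\frac14\min(p-1,1)$.

\begin{proposition}\label{spec}
There are $\eta>0$, a set $\Sigma\ni0$ of bounded cardinality and diameter, and a multiplier $m$ supported within $O(\delta^\eta)$ of $\Sigma$, with $m(0)=1$ and $\|m\|_W\lesssim1$, such that on the window
\begin{align}
|u-m(A)u|&\lesssim\delta^{-c_1/2}a^p,&&|x|\le2X,\label{spec1}\\
|Q-T(m(A)u)|&\lesssim\LL^Ca^pe^{-(X-|x|)}+\delta^{c_1/2}a^p,&&|x|\le X,\label{spec2}\\
|(1-\chi(A/\lambda_1))u|&\lesssim\LL^Ca^p,&&|x|\le2X,\label{spec3}
\end{align}
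where $\lambda_1$ is a large constant.
\end{proposition}
\begin{proof}
Let $\theta=\delta^\eta$ and $\Sigma_1=\Lambda$. Let $\Sigma_{k+1}$ be the set of sums of $n_0$ elements of $\Sigma_k$. Put $m_0=0$ and
\[
1-m_k(\lambda)=\prod_{\sigma\in\Sigma_k}\Big(1-\chi\Big(\frac{\lambda-\sigma}{(4n_0)^k\theta}\Big)\Big).
\]
Then $\|m_k\|_W\lesssim_k1$, and $1-m_{k+1}(A)$ annihilates $T(m_k(A)u)$ and its conjugate. Let $E_k$ be the supremum of $|u-m_k(A)u|$ on the window for $|x|\le2X$.

Apply Lemma~\ref{resolvent} with $n=1-m_{k+1}$. For $|y|\le X$, subtract $T(m_k(A)u)$ from $Q$. On the window $|m_k(A)u|\lesssim\min(\phi,\delta^{1/4})$, so by \eqref{taylor} what remains is $O(\delta^{c_1}E_k+\LL^Ca^p)$. For $|y|\ge X$ and all $t$, we have $Q=e^{-i\omega t}f(\psi)+O(\LL^2a\phi^{p-1})$. Since $n$ vanishes near $\pm\omega$, we may replace $f(\psi)$ by $(1-\chi(4A/\theta))f(\psi)$ and use Lemma~\ref{slow}. Altogether,
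\[
E_{k+1}\lesssim_k\theta^{-C}\LL^C\big(\delta^{c_1}E_k+a^p\big),
\]
with $C$ independent of $k$ and $\eta$. Choose $\eta$ so small that $\theta^{-C}\LL^C\le\delta^{-c_1/2}$. Since $a\gtrsim\delta^C$, finitely many steps give \eqref{spec1}, and \eqref{spec2} follows. One more step, with $\theta=1$ and $n=1-\chi(\cdot/\lambda_1)$, gives \eqref{spec3}.
\end{proof}

\begin{proposition}\label{sums}
There are admissible sums $\Psi_\pm$, with $\Psi_+$ nontrivial, such that for every $M$ the difference
\[
a^{-1}\psi(t,\pm(X+x))-\Psi_\pm(t,x)
\]
is negligible uniformly for $|t|\le\LL^M$ and $-M\log\LL\le x\le\LL^M$.
\end{proposition}
\begin{proof}
We treat the sign $+$. For the other sign the proof is the same, without its last sentence. Group the numbers in $\{0\}\cup(\omega+\Sigma)$ into clusters of negligible diameter, at mutual distance at least $\LL^{-C}$. Choose representatives $\tau_j$, taking $0$ and $\tau_0=\omega$ for their own clusters. Let $\chi_j$ be disjointly supported cutoffs around $\tau_j$, at scale comparable to $\LL^{-C}$.

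Let $X-M\log\LL\le x\le X$, so that $\|\psi(x)\|\lesssim\LL^{C_M}a$. By \eqref{spec1}, $\psi/a$ differs negligibly on the window from $\sum_j\chi_j(A)m(A-\omega)\psi/a$. Each term is $O(\LL^{C_M})$, and its spectrum lies at negligible distance from $\tau_j$. By Bernstein's inequality, on every polynomial time range,
\[
a^{-1}\psi(t,x)=\sum_jd_j(x)e^{i\tau_jt}+\text{negligible},\qquad d_j(x):=a^{-1}\chi_j(A)\psi(0,x).
\]
By \eqref{far} and $\|\psi(y)\|\lesssim y^{-\nu}$, the quantity $a^{-1}\int_0^\infty\jap s^{1/2}\|f(\psi)(x+s)\|\ud s$ is negligible. So \eqref{half} shows that $d_j(x)$ is negligible when $\tau_j<0$, and we drop these terms.

Put $\kappa_j=\sqrt{\tau_j}$. By \eqref{poisson} and the decay of the kernel of $\mathcal P_r$,
\[
a^{-1}\psi(t,x+r)=\sum_jd_j(x)e^{i\kappa_j^2t-\kappa_jr}+\text{negligible}
\]
on polynomial ranges of $t$ and $r\ge0$. Take $r=X-x$ and compare coefficients. This shows that $d_j(x)e^{-\kappa_j(X-x)}$ differs negligibly from $d_j:=d_j(X)$, and it proves the approximation. The $d_j$ are bounded, because $|\psi(t,X)|\lesssim a$ on the window.

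By \eqref{growth}, the quantities $d_0(x)-\phi(x)/a$ and $d_j(x)$, $j\ge1$, are $O(\LL^Ce^{(\sqrt\omega-c)(X-x)})$. Take $X-x=M\log\LL$ with $M$ arbitrarily large. It follows that $d_0\to1$, and that $d_j$ is negligible for $j\ge1$ unless $\lim\kappa_j\le\kappa-c$. Dropping the negligible terms, we obtain an admissible sum. Finally, $|\sum_{j\ge1}d_j|=|u(0,X)|/a+o(1)\ge\frac14-o(1)$.
\end{proof}

\section{Proof of the main results}\label{s7}
\begin{proof}[Proof of Theorem~\ref{rigid}]
We continue with the sequence of Section~\ref{s6}. Let $t_0,x_0,N,C_1$ be given by Proposition~\ref{emission} for the sums of Proposition~\ref{sums}. Let $M$ be a large constant. The exponents $C$ below do not depend on $M$.

We first continue the beam through the solitary wave. For $e^{i(\omega+k^2)t-ikx}(\mathsf m,\mathsf n)$ to solve the transpose of the linear system for $(u,\bar u)$, we need
\[
\mathsf m''-2ik\mathsf m'+V_1\mathsf m+V_2\mathsf n=0,\qquad\mathsf n''-2ik\mathsf n'-2(k^2+\omega)\mathsf n+V_1\mathsf n+V_2\mathsf m=0 .
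\]
We solve these equations in powers of $1/k$, with $\mathsf m_0=1$, $\mathsf n_0=\mathsf n_1=0$, $\mathsf m_j(+\infty)=0$ for $j\geq1$, and
\[
2i\mathsf m_{j+1}'=\mathsf m_j''+V_1\mathsf m_j+V_2\mathsf n_j,\qquad2\mathsf n_{j+2}=\mathsf n_j''-2i\mathsf n_{j+1}'-2\omega\mathsf n_j+V_1\mathsf n_j+V_2\mathsf m_j .
\]
All $\mathsf m_j'$ and $\mathsf n_j$, and their derivatives, are $O(\phi^{p-1})$. Truncate the series so that the residual is $O(k^{-M}\phi^{p-1})$. Put $\mu(k)=\mathsf m(-\infty,k)$ and
\[
(W_1,W_2)=e^{i\omega t}\int g(s)\,e^{ik^2(t-t_0)-ik(x-X-x_0)}(\mathsf m,\mathsf n)(x,k)\ud s,\qquad k=K+Bs .
\]
The spectrum of $W$ lies in $[K^2/2,\infty)$. Carlson's inequality gives $\|W(\cdot,x)\|_{L^1_t}\lesssim\LL\jap x^{1/2}$, and $W$ decays rapidly for $|t-t_0|\gg\jap x+\LL$.

Pair $W$ with \eqref{ueq} and its conjugate. The boundary terms at $t=\pm\infty$ vanish, since $u$ is non-radiating and the mass of $W$ leaves every compact set. The residual sees only the high frequencies of $u$. For $|x|\le2X$ we estimate these by \eqref{spec3}. For $|x|\ge2X$ we use \eqref{far} and $\phi^{p-1}\lesssim a^{2(p-1)}e^{-c(|x|-2X)}$. This gives
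\begin{equation}\label{identity}
\iint\big(W_1Q+W_2\bar Q\big)\ud t\ud x=O(\LL^{C-M}a^p).
\end{equation}

We now split the integral. On $|x|\le X-M\log\LL$, the function $T(m(A)u)$ has bounded spectrum and does not contribute. By \eqref{spec2}, this region contributes $O(\LL^{C-M}a^p)$.

On $|x|\ge X-M\log\LL$, the factor $\phi^{p-1}$ is negligible, and $|Q|\lesssim\LL^{C_M}a^p$. Up to a negligible multiple of $a^p$, we may therefore drop $W_2$ and replace $\mathsf m$ by its limit at $\pm\infty$. In $Q$, the term $f(\phi)$ is independent of $t$ and does not contribute. The terms $V_1u+V_2\bar u$ contribute a negligible multiple of $a^p$, by the same bounds as for the residual. Only $e^{-i\omega t}f(\psi)$ remains.

By Lemma~\ref{slow} with $\theta=1$, the region $|x|\ge X+\LL^M$ contributes $O(\LL^{C-M/2}a^p)$. In the two remaining regions, (A1) and Proposition~\ref{sums} allow us to replace $f(\psi)$ by $-c_0a^p\calN(\Psi_\pm)$. Thus \eqref{identity} says that the sum of the two integrals in Proposition~\ref{emission} is $O(\LL^{C-M/2})$. The first has modulus at least $\LL^{-C_1}$, and the second is negligible. For $M>2(C+C_1)$ this is a contradiction.
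\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply the Galilean transformation of Proposition~\ref{morawetz}, and let $t_n\to\infty$. By Proposition~\ref{pointwise}, every limit solution is localized, with a constant independent of $\eps$. For small $\eps$, Theorem~\ref{rigid} shows that it is a solitary wave at rest.

The orthogonality conditions in \eqref{mod} involve only exponentially decaying functions, so they pass to the limit. By the uniqueness of the decomposition, $\beta(t_n)\to0$ and $v(t_n,y(t_n)+\cdot)\to0$ locally uniformly along a subsequence. Since $t_n$ was arbitrary, these limits hold as $t\to\infty$. Then \eqref{modeq} gives $\dot y\to0$ and $\dot\omega\to0$. Undoing the Galilean transformation completes the proof.
\end{proof}

\end{document}
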